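\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wid}{\mathrm{w}}
\newcommand{\HW}{\mathrm{HW}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sech}{sech}
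\DeclareMathOperator{\arctanh}{arctanh}

\title{Information and efficiency in Ising models at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to dimension-free constants, the Fisher information of every Ising model of bounded width whose susceptibility stays bounded under small changes of the external field. This includes ferromagnets in a non-zero field, on any graph and at any temperature. We show that this condition is necessary and sufficient for pseudo-likelihood to stay within a constant factor of the Cram\'er--Rao bound under such changes. Moreover every model of bounded width, critical or not, has a small perturbation at which pseudo-likelihood is within a constant factor of that bound. For ferromagnets in a field we prove local asymptotic normality and efficiency of maximum likelihood from one sample, and find the sample complexity of arbitrary classes of models. In particular we obtain the exact condition for consistency, the optimal rate and the optimal constant for joint estimation of the inverse temperature and the field. The main tool is a Hanson--Wright inequality for general measures on the hypercube, which needs no mixing assumption.
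\end{abstract}

\section{Introduction}

Let $J$ be a symmetric $n\times n$ matrix with zero diagonal, and let $h\in\R^n$. The Ising model with couplings $J$ and field $h$ is the law on $\Omega:=\{-1,1\}^n$ given by
\begin{equation}\label{eq:ising}
\P_{J,h}(x)=\frac{1}{Z(J,h)}\exp\Big(\frac12x'Jx+h'x\Big).
\end{equation}
In spatial and network data one often sees a single draw from \eqref{eq:ising}, with $(J,h)$ in a known family. Since $Z(J,h)$ is hard to compute, the usual estimator is Besag's maximum pseudo-likelihood estimator (MPLE) \cite{Besag}. Its consistency for one parameter was studied in \cite{Chatterjee,BM}. Ghosal and Mukherjee \cite{GM} treated the family $(J,h)=(\beta A_n,B\one)$, where $A_n$ is non-negative with bounded row sums, $\beta>0$ and $B\ne0$. They proved $\sqrt n$ consistency on sparse graphs and on irregular graphs. They ruled out consistent estimation on dense Erd\H os--R\'enyi graphs, and conjectured that the rate $\sqrt n$ is unattainable on all regular graphs of diverging degree. Upper bounds now exist for much larger families \cite{DDDK,DDDGK,DKY} and for related models \cite{MMK,MSW}, and there is a central limit theory for the MPLE \cite{Deb}.

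These results leave open how much information the sample contains, and how much of it pseudo-likelihood discards. The MPLE can be analyzed at any temperature because its score is conditionally centered. The Fisher information, on the other hand, is the variance of a quadratic form under \eqref{eq:ising}. On general graphs such variances have been controlled through Dobrushin's condition or functional inequalities for the Glauber dynamics \cite{GLP,AKPS,GSS}. The efficiency guarantees for pseudo-likelihood in \cite{KHR,AJKPV} rest on inequalities of the same kind. These inequalities fail already for the low temperature Curie--Weiss model in a small field. Accordingly, the lower bounds in \cite{DDDK,DDDGK} are worst case statements, and exact likelihood asymptotics have been obtained for particular graphs, such as complete graphs \cite{CG}, dense regular graphs \cite{XM} and subcritical inhomogeneous random graphs \cite{MBCB}.

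This paper shows that both questions are governed by the covariance matrix of the spins, whether or not the dynamics mixes quickly.

\subsection{Main results}

We write $\|\cdot\|_2$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $D(\cdot\|\cdot)$ for Kullback--Leibler divergence and $\TV$ for total variation distance. A function on $\Omega$ is identified with the multi-affine polynomial which extends it. Thus $\partial_if$ does not depend on $x_i$, and we set $\partial_S:=\prod_{i\in S}\partial_i$. For a probability measure $\mu$ on $\Omega$, let $\mu^f$ be the probability measure proportional to $e^f\mu$. The constants $c,C>0$, and those implicit in $\asymp$, never depend on $n$.

\begin{defn}
A \emph{quadratic} is a function $f(x)=\frac12x'Vx+v'x$, where $V$ is symmetric with zero diagonal. The letters $V,v$ always denote the coefficients of $f$. If $\mu$ has mean vector $m$, set
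\[
\sigma(f)^2=\sigma_\mu(f)^2:=\|V\|_F^2+\|Vm+v\|_2^2,\qquad \wid(f):=\max_i\Big(|v_i|+\sum_j|V_{ij}|\Big).
\]
The \emph{width} of $\P_{J,h}$ is $\wid(\frac12x'Jx+h'x)$, and its local fields are $\phi_i(x):=(Jx+h)_i$. We call $\P_{J,h}$ \emph{$\gamma$-bounded} if $\|J\|_2\le\gamma$ and $\max_i\E\phi_i^2\le\gamma^2$. Every model of width at most $\gamma$ is $\gamma$-bounded.
\end{defn}

\begin{defn}
The \emph{susceptibility} of $\mu$ is $\chi(\mu):=\|\Cov_\mu(X)\|_2$. For $K\ge1$, we call $\mu$ \emph{$K$-non-critical} if
\[
\chi(\mu^{u'x})\le K\quad\text{for all }u\in\R^n\text{ with }\|u\|_\infty\le K^{-1/2}.
\]
For $\rho\in(0,1]$, we call $\mu$ \emph{$\rho$-zero-free} if $\E_\mu e^{z'X}\neq0$ for all $z\in\mathbb C^n$ with $\|z\|_\infty<\rho$.
\end{defn}

Both conditions involve only small fields. Nothing is assumed about large fields, or about the law obtained by fixing some spins. The second condition implies the first, by an argument similar to those of \cite{AASV,CLV} which is given in the appendix.

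\begin{ppn}\label{ppn:zero}
A $\rho$-zero-free measure is $16\rho^{-2}$-non-critical.
\end{ppn}

Here are three examples. The notation $J\ge0$ is meant entrywise.
\begin{enumerate}
\item[(a)] Let $J\ge0$ and $\min_ih_i\ge b>0$. The Lee--Yang theorem \cite{LY} says that $Z(J,z)\ne0$ when all $z_i$ have positive real part. So $\P_{J,h}$ is $\min(b,1)$-zero-free, however large $J$ is.
\item[(b)] Let $J\ge0$ and let $h$ be arbitrary. The FKG inequality and \cite[Corollary 1.3]{DSS} give $0\le\Cov_{J,h}(X_i,X_j)\le\Cov_{J,0}(X_i,X_j)$. So $\P_{J,h}$ is $\chi(\P_{J,0})$-non-critical.
\item[(c)] Let $J$ have entries of both signs, and spectrum in an interval of length $\ell<1$. The Poincar\'e inequality of \cite{EKZ} gives $\chi(\P_{J,h})\le(1-\ell)^{-1}$ for every $h$, so $\P_{J,h}$ is $(1-\ell)^{-1}$-non-critical.
\end{enumerate}

Say that $\mu$ satisfies $\HW(K)$, where $K\ge1$, if every quadratic with $\|V\|_2\le1/K$ obeys
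\begin{equation}\label{eq:HW}
\log\E_\mu e^{f-\E_\mu f}\le K^2\|V\|_F^2+K\|Vm+v\|_2^2 .
\end{equation}
This is the Hanson--Wright inequality, in the form it takes for a Gaussian vector with covariance of order $K$. Our first theorem is not restricted to Ising models.

\begin{thm}\label{thm:HW}
There is an absolute constant $C_0$ such that every $K$-non-critical measure $\mu$ on $\Omega$ satisfies $\HW(C_0K)$. In addition, every function $f:\Omega\to\R$ obeys
\begin{equation}\label{eq:poly}
\Var_\mu(f)\le\sum_{S\ne\emptyset}|S|!\,(C_0K)^{|S|}(\E_\mu\partial_Sf)^2 .
\end{equation}
\end{thm}

We use this to compare pseudo-likelihood with likelihood.

\begin{defn}
The log pseudo-likelihood of $\P=\P_{J,h}$ is $\sum_i(x_i\phi_i-\log2\cosh\phi_i)$. Along the family $t\mapsto\P^{tf}$, its derivative and its expected negative second derivative at $t=0$ are
\[
S_f:=\sum_i(X_i-\tanh\phi_i)\,\partial_if,\qquad \cE(f):=\sum_i\E\big[\sech^2(\phi_i)(\partial_if)^2\big].
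\]
For a vector $T=(T_1,\dots,T_k)$ of linearly independent quadratics, define symmetric matrices by
\[
\theta'\cI\theta=\Var(\theta'T),\qquad\theta'\cH\theta=\cE(\theta'T),\qquad\theta'\cG\theta=\E S_{\theta'T}^2 .
\]
In the family $\P^{\theta'T}$ at $\theta=0$, the Cram\'er--Rao bound is $\cI^{-1}$, and the sandwich covariance of the MPLE is $\cH^{-1}\cG\cH^{-1}$. The \emph{loss of efficiency} $\cL(\P)$ is the least $L$ such that $\cH^{-1}\cG\cH^{-1}\preceq L\,\cI^{-1}$ for every $k$ and every $T$.
\end{defn}

\begin{thm}\label{thm:info}
Let $\P$ be a $\gamma$-bounded Ising model.
\begin{enumerate}
\item[(a)] Suppose $\P$ is $K$-non-critical. Then $\cL(\P)\le C$, and for every quadratic $f$,
\begin{equation}\label{eq:equiv}
\Var(f)\asymp\cE(f)\asymp\E S_f^2\asymp\sigma(f)^2,\qquad \TV(\P,\P^f)\asymp\min\{1,\sigma(f)\}.
\end{equation}
The constants depend only on $(\gamma,K)$. If the width is at most $\gamma$, then $\cL(\P)\le C(\gamma)K^2$.
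\item[(b)] With no further assumption, $\chi(\P)\le C(\gamma)\cL(\P)$.
\item[(c)] Let $\P_{J_n,h_n}$ be a sequence of models of bounded width. There is a $\delta>0$ with
\[
\sup_n\sup_{\|u\|_\infty\le\delta}\cL(\P_{J_n,h_n+u})<\infty
\]
if and only if there is a $K$ such that all the $\P_{J_n,h_n}$ are $K$-non-critical.
\end{enumerate}
\end{thm}

Every Ising model has the form $\P^f$, so \eqref{eq:equiv} gives the distance from $\P$ to any other Ising model. By example (b), a zero field ferromagnet of bounded width has $c\chi\le\cL\le C\chi^2$ at every temperature.

Part (b) shows that likelihood can be far better than pseudo-likelihood at a phase transition. The next theorem shows that this advantage is never uniform over a neighborhood in the space of Ising models. There is no assumption on signs, temperature or susceptibility.

\begin{thm}\label{thm:dense}
Let $\P$ be any Ising model of width at most $\gamma$, and let $\varepsilon\in(0,1]$. There is a quadratic $g$ such that $\Q:=\P^g$ has the following properties.
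\begin{enumerate}
\item[(a)] The couplings and local fields change little: $\|\nabla^2g\|_2\le\varepsilon$ and $\max_i\E_\Q(\partial_ig)^2\le\varepsilon^2$.
\item[(b)] $\Q$ satisfies $\HW(12/\varepsilon)$. Moreover $\cL(\Q)\le C$ and \eqref{eq:equiv} holds for $\Q$, with constants depending only on $(\gamma,\varepsilon)$.
\end{enumerate}
\end{thm}

The perturbation $g$ need not preserve the graph of $\P$.

Under the zero-free condition the classical likelihood theory holds exactly, from one observation.

\begin{thm}\label{thm:lan}
Fix $\gamma,\rho,k$. For each $n$, let $\P_n$ be a $\rho$-zero-free Ising model of width at most $\gamma$, and let $T=(T_1,\dots,T_k)$ be quadratics with $\wid(T_j)\le\gamma$. Consider the family $\P_{n,\theta}:=\P_n^{(\theta-\theta_0)'T}$, and let $X$ be one sample from $\P_{n,\theta_0}$. Suppose the least eigenvalue $\lambda_n$ of $\cI_n:=\Cov(T)$ tends to infinity.
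\begin{enumerate}
\item[(a)] The family is locally asymptotically normal. That is, $\Delta_n:=\cI_n^{-1/2}(T-\E T)$ converges in law to $N(0,I_k)$, and uniformly for $t$ in bounded sets,
\[
\log\frac{\P_{n,\theta_0+\cI_n^{-1/2}t}(X)}{\P_{n,\theta_0}(X)}=t'\Delta_n-\frac12\|t\|_2^2+O(\lambda_n^{-1/2}).
\]
\item[(b)] With probability tending to one the maximum likelihood estimator (MLE) $\hat\theta_n$ exists, and $\cI_n^{1/2}(\hat\theta_n-\theta_0)=\Delta_n+o_p(1)$. The same expansion holds for any estimator which maximizes the log likelihood up to $o_p(1)$.
\item[(c)] With probability tending to one the MPLE $\tilde\theta_n$ exists, and $\cI_n^{1/2}(\tilde\theta_n-\theta_0)=O_p(1)$.
\end{enumerate}
\end{thm}

By the H\'ajek--Le Cam theory \cite[Chapter 8]{vdV}, parts (a) and (b) make the MLE locally asymptotically minimax, with the exact constant, for bounded bowl-shaped losses. Part (c) says that the MPLE has the optimal rate in every direction. The condition $\lambda_n\to\infty$ cannot be weakened: without it, \eqref{eq:equiv} rules out locally uniformly consistent estimation.

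We next allow arbitrary classes of models. Let $\cF(\gamma,b)$ be the set of $\P_{J,h}$ of width at most $\gamma$ with $J\ge0$ and $\min_ih_i\ge b>0$. For two models with couplings $J_\P,J_\Q$ and means $m_\P,m_\Q$, set
\[
d(\P,\Q)^2:=\|J_\P-J_\Q\|_F^2+\|m_\P-m_\Q\|_2^2 .
\]
For a non-empty class $\cC$, let $M(r)$ be the largest number of members of $\cC$ whose pairwise distances all lie in $[r,4r]$. Put $N_\cC(\varepsilon):=\sup_{r\ge\varepsilon}r^{-2}\log M(r)$.

\begin{thm}\label{thm:class}
The following hold with constants depending only on $(\gamma,b)$.
\begin{enumerate}
\item[(a)] For all $\P,\Q\in\cF(\gamma,b)$,
\[
D(\P\|\Q)\asymp-\log\sum_x\sqrt{\P(x)\Q(x)}\asymp d(\P,\Q)^2.
\]
\item[(b)] Suppose we observe $N\ge1$ independent samples from an unknown $\P\in\cC\subset\cF(\gamma,b)$. If $N\ge C(N_\cC(\varepsilon)+\varepsilon^{-2})$, some estimator has $d(\hat\P,\P)\le C\varepsilon$ with probability at least $0.9$ for every $\P\in\cC$. If $N\le cN_\cC(\varepsilon)$, every estimator has $d(\hat\P,\P)\ge\varepsilon/2$ with probability at least $1/4$ for some $\P\in\cC$.
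\end{enumerate}
\end{thm}

Thus, up to constants, one sample from a ferromagnet in a field has the same divergences as one observation of $(J,m)$ in standard Gaussian noise. If $\cC$ is connected and has diameter greater than $\varepsilon$, then $M(\varepsilon)\ge2$. The term $\varepsilon^{-2}$ can then be dropped, and the two sample sizes in (b) agree up to constants.

\begin{remark}
By Griffiths' inequality, the product measure with the same mean as $\P_{J,h}\in\cF(\gamma,b)$ also lies in $\cF(\gamma,b)$. Part (a) therefore bounds the error of the mean field approximation to $\log Z(J,h)$ by $C\|J\|_F^2$. An error of $o(n)$ for mean field matrices was proved in \cite{BasakM}. The bound of Deb and Mukherjee \cite{DM} has an additional term, which measures the irregularity of the row sums.
\end{remark}

Finally we return to the problem of \cite{GM}. Let $A_n\ne0$ be symmetric and non-negative with zero diagonal. Suppose its row sums $\cR_n(i)$ are at most $\gamma$, and denote their average by $\bar\cR_n$. Put $\Theta:=\{(\beta,B):\beta>0,B\ne0\}$ and
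\[
s_n^2:=\|A_n\|_F^2+\sum_{i=1}^n(\cR_n(i)-\bar\cR_n)^2 .
\]

\begin{thm}\label{thm:joint}
Let $X$ be one sample from $\P_{\beta A_n,B\one}$, where $(\beta,B)\in\Theta$.
\begin{enumerate}
\item[(a)] The two eigenvalues of the Fisher information of $(\beta,B)$ have orders $s_n^2$ and $n$.
\item[(b)] No estimator satisfies $\hat\beta_n-\beta=o_p(1/(1+s_n))$ at every point of a non-empty open subset of $\Theta$, even along a subsequence.
\item[(c)] If $s_n\to\infty$, all conclusions of Theorem \ref{thm:lan} hold at every point of $\Theta$. In particular the MPLE has error $O_p(1/s_n)$, and the MLE is asymptotically normal and efficient.
\end{enumerate}
Hence $(\beta,B)$ can be estimated consistently if and only if $s_n\to\infty$.
\end{thm}

Upper bounds for the MPLE of a related form, with logarithmic factors, are in \cite{DDDGK}. For nearly regular matrices, the partition function estimate of \cite{DM} offers another route to a lower bound on the rate. Theorem \ref{thm:joint} covers every matrix and every parameter, and identifies the limit experiment.

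\begin{remark}
An efficient estimator of $(\beta,B)$ can be computed in randomized polynomial time. The algorithm of \cite{JS} approximates the log likelihood within $1/n$ on a grid of mesh $n^{-2}$ in $[0,\log n]\times[-\log n,\log n]$. The log likelihood is $Cn$-Lipschitz, so Theorem \ref{thm:lan}(b) applies to the best grid point.
\end{remark}

\subsection{Interpretation for graphs}

Let $A_n$ be the adjacency matrix of a graph divided by its average degree $\bar d$, and suppose the degrees satisfy $\max_id_i=O(\bar d)$. Then $s_n^2=n/\bar d+\sum_i(d_i/\bar d-1)^2$. Sparsity and irregularity are thus the only two sources of information which separate $\beta$ from $B$.
\begin{itemize}
\item On every $d$-regular graph the optimal error is of order $\sqrt{d/n}$. So $\sqrt n$ consistency is impossible when $d\to\infty$, as conjectured in \cite{GM}, and consistency is possible exactly when $d=o(n)$.
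\item On an Erd\H os--R\'enyi graph with $np_n\gg\log n$, the optimal error is of order $\sqrt{p_n}$.
\item The rate $\sqrt n$ is attainable exactly when $1/\bar d+n^{-1}\sum_i(d_i/\bar d-1)^2$ is bounded away from zero.
\end{itemize}

Section \ref{sec:HW} proves Theorem \ref{thm:HW}. Section \ref{sec:info} contains the proofs of Theorems \ref{thm:info} and \ref{thm:dense}, and Section \ref{sec:stat} those of Theorems \ref{thm:lan}, \ref{thm:class} and \ref{thm:joint}. Proposition \ref{ppn:zero} and two lemmas are proved in the appendix.

\section{Proof of Theorem \ref{thm:HW}}\label{sec:HW}

We observe $X$ through a very noisy channel. The output turns out to be a high temperature system, and a polynomial in $X$ is the conditional expectation of a polynomial of the same degree in the output. The link between the Hessian of a noisy law and posterior covariances is familiar from stochastic localization \cite{CE}, and the effect of such noise on Gibbs measures was studied in \cite{EFHR}.

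We will use the following fact several times. If $M$ is symmetric, then
\begin{equation}\label{eq:schur}
|E_{ij}|\le CM_{ij}^2\ \text{ for all }i,j\quad\Longrightarrow\quad\|E\|_2\le C\|M\|_2^2 .
\end{equation}
Indeed, all absolute row and column sums of $E$ are at most $C\|M\|_2^2$.

The first lemma is due to Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV}. The appendix gives a short proof.

\begin{lem}\label{lem:poincare}
There is an absolute constant $\varepsilon_0\in(0,1/2]$ with the following property. If $\pi\propto e^H$ on $\Omega$ and $\max_{y\in\Omega}\|\nabla^2H(y)\|_2\le\varepsilon_0$, then $\Var_\pi(F)\le2\E_\pi\|\nabla F\|_2^2$ for every $F$.
\end{lem}

\begin{lem}\label{lem:noise}
Let the law of $X$ be $K$-non-critical, and put $\delta:=c_1K^{-1/2}$, where $c_1\le1/2$ is a small absolute constant. Given $X$, let $Y_1,\dots,Y_n$ be independent signs with $\E(Y_i|X)=\delta X_i$. Then the law $\pi=e^H$ of $Y$ satisfies $\max_{y\in\Omega}\|\nabla^2H(y)\|_2\le\varepsilon_0/2$.
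\end{lem}

\begin{proof}
We have $\pi(y)=2^{-n}\E\prod_i(1+\delta y_iX_i)>0$. The law of $X$ given $Y=y$ is the tilt of the law of $X$ by the field $y\arctanh\delta$. Since $\arctanh\delta\le2\delta\le K^{-1/2}$, its covariance matrix $\Sigma_y$ has norm at most $K$.

Let $y^i$ and $y^{ij}$ denote $y$ with the indicated coordinates flipped, and set
\[
L_i:=\frac{1-\delta y_iX_i}{1+\delta y_iX_i}=\frac{1+\delta^2-2\delta y_iX_i}{1-\delta^2}.
\]
Write $\E_y$ for expectation given $Y=y$. Then $\pi(y^i)/\pi(y)=\E_yL_i$, and $\pi(y^{ij})/\pi(y)=\E_yL_iL_j$ for $i\neq j$. Hence
\[
e^{4y_iy_j\partial_{ij}H(y)}=\frac{\pi(y)\pi(y^{ij})}{\pi(y^i)\pi(y^j)}=1+\alpha_i\alpha_j\Sigma_y(i,j),\qquad\alpha_i:=\frac{2\delta y_i}{1+\delta^2-2\delta y_i\E_yX_i}.
\]
As $|\alpha_i|\le8\delta$, the matrix $(\alpha_i\alpha_j\Sigma_y(i,j))$ has norm at most $64c_1^2$. It is positive semi-definite, so its off-diagonal part obeys the same bound. Take logarithms, and apply \eqref{eq:schur} to the error in $\log(1+s)=s+O(s^2)$. This gives $\|\nabla^2H(y)\|_2\le Cc_1^2$, which is at most $\varepsilon_0/2$ for small $c_1$.
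\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HW}]
Let $X\sim\mu$, let $Y$ be as in Lemma \ref{lem:noise}, and put $F(y):=f(y/\delta)$. Since $f$ is multi-affine,
\begin{equation}\label{eq:unbiased}
\E(F(Y)|X)=f(X),\qquad\E\,\partial_SF(Y)=\delta^{-|S|}\,\E\,\partial_Sf(X).
\end{equation}
Lemma \ref{lem:poincare} gives $\Var_\pi(F)\le2\sum_i(\E_\pi\partial_iF)^2+2\sum_i\Var_\pi(\partial_iF)$. Iterating this and using \eqref{eq:unbiased},
\[
\Var_\mu(f)\le\Var_\pi(F)\le\sum_{S\ne\emptyset}|S|!\,(2\delta^{-2})^{|S|}(\E_\mu\partial_Sf)^2 .
\]
This proves \eqref{eq:poly}.

Now let $f$ be a quadratic, and suppose that $W:=\nabla^2F=\delta^{-2}V$ has $\|W\|_2\le\varepsilon_0/2\le1/4$. Then Lemma \ref{lem:poincare} applies to $\pi^{tF}$ for every $t\in[0,1]$. Use the subscript $t$ for this measure, and put $a_t:=\E_t\nabla F$. Applying the lemma to $F$ and to each $\partial_iF$ gives
\[
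\Var_t(F)\le U(t):=2\|a_t\|_2^2+4\|W\|_F^2 .
\]
Applying it to the affine function $a_t'\nabla F$ gives
\[
U'(t)=4\Cov_t(a_t'\nabla F,F)\le4\sqrt2\,\|W\|_2\|a_t\|_2\sqrt{U(t)}\le U(t).
\]
So $U(t)\le e^tU(0)$. By \eqref{eq:unbiased} and Jensen's inequality,
\[
\log\E_\mu e^{f-\E f}\le\log\E_\pi e^{F-\E F}=\int_0^1(1-t)\Var_t(F)\,dt\le U(0).
\]
Finally $U(0)=2\delta^{-2}\|Vm+v\|_2^2+4\delta^{-4}\|V\|_F^2$. Thus $\HW(C_0K)$ holds with $C_0:=2/(\varepsilon_0c_1^2)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:info} and Theorem \ref{thm:dense}}\label{sec:info}

We begin with estimates which hold at every temperature. They rest on conditional centering, as in \cite{Chatterjee}.

\begin{lem}\label{lem:score}
Let $\P$ be $\gamma$-bounded. With constants depending only on $\gamma$, every quadratic satisfies
\[
\cE(f)^2\le\Var(f)\,\E S_f^2,\qquad\E S_f^2\le C\,\E\|\nabla f\|_2^2,\qquad\E\|\nabla f\|_2^2\ge c\,\sigma(f)^2 .
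\]
\end{lem}

\begin{proof}
Put $\xi_i:=X_i-\tanh\phi_i$ and $\omega_i:=\sech^2\phi_i$. Conditioning on all spins but $X_i$ gives $\E[\xi_iF]=\E[\omega_i\partial_iF]$ for every function $F$. Since $\partial_if$ is free of $x_i$, it follows that
\begin{equation}\label{eq:parts}
\E[S_fF]=\sum_i\E[\omega_i\,\partial_if\,\partial_iF].
\end{equation}
Taking $F=f-\E f$ and using Cauchy--Schwarz proves the first claim.

Let $\tau_{ij}:=\partial_i(\tanh\phi_j)$. Then $|\tau_{ij}|\le|J_{ij}|$ and $\tau_{ij}=J_{ij}\omega_j+O(J_{ij}^2)$, so $\|\tau\|_2\le C$ by \eqref{eq:schur}. The product rule on $\Omega$ is $\partial_i(FG)=F\partial_iG+G\partial_iF-2x_i\partial_iF\partial_iG$. It gives
\[
\partial_iS_f=\partial_if+\sum_{j\ne i}\big(V_{ij}\xi_j-\tau_{ij}\partial_jf+2x_i\tau_{ij}V_{ij}\big).
\]
Hence $\|\nabla S_f\|_2\le C\|\nabla f\|_2+\|V\xi\|_2+2\gamma\|V\|_F$. Now \eqref{eq:parts} with $F=S_f$ yields
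\begin{equation}\label{eq:score}
\E S_f^2\le C\big(\E\|\nabla f\|_2^2+\E\|V\xi\|_2^2+\|V\|_F^2\big).
\end{equation}
For $V=0$ this reads $\E(v'\xi)^2\le C\|v\|_2^2$. Applying it to each row of a general $V$ gives $\E\|V\xi\|_2^2\le C\|V\|_F^2$.

Markov's inequality gives $\E\omega_i\ge\frac34\sech^2(2\gamma)$. So the first claim, applied to linear functions, shows that $\Var(v'X)\ge c\|v\|_2^2$. Therefore
\begin{equation}\label{eq:grad}
\E\|\nabla f\|_2^2=\|Vm+v\|_2^2+\tr(V\Cov(X)V)\ge c\,\sigma(f)^2 .
\end{equation}
This is the third claim. Together with \eqref{eq:score} it gives the second.
\end{proof}

\begin{lem}\label{lem:equiv}
If $\P$ is $\gamma$-bounded and satisfies $\HW(K)$, then \eqref{eq:equiv} holds and $\cL(\P)\le C$, with constants depending only on $(\gamma,K)$.
\end{lem}

\begin{proof}
Let $f\ne0$, and write $\sigma=\sigma(f)$ and $\bar f=f-\E f$. Apply \eqref{eq:HW} to $tf$ with $t\to0$, and to $\pm f/(K\sigma)$. This gives
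\begin{equation}\label{eq:moments}
\Var(f)\le2K^2\sigma^2,\qquad\chi(\P)\le2K,\qquad\E e^{|\bar f|/(K\sigma)}\le2e .
\end{equation}
By the identity in \eqref{eq:grad} and Lemma \ref{lem:score}, also $\E S_f^2\le C\sigma^2$.

Apply the last bound in \eqref{eq:moments} to the linear part of $\partial_if$. Since $\Cov(X)\succeq cI$, we obtain $\E(\partial_if)^4\le C(\E(\partial_if)^2)^2$. By the Cauchy--Schwarz and Markov inequalities,
\[
\E\big[(\partial_if)^21\{|\phi_i|>L\}\big]\le\frac{C\gamma}{L}\,\E(\partial_if)^2\le\frac12\E(\partial_if)^2
\]
for a large constant $L$. Hence $\cE(f)\ge\frac12\sech^2(L)\,\E\|\nabla f\|_2^2\ge c\sigma^2$. The inequality $\cE(f)^2\le\Var(f)\E S_f^2$ now forces all three quantities to have order $\sigma^2$.

If $\cG\preceq C_1\cH$ and $\cI\preceq C_2\cH$, then
\begin{equation}\label{eq:sandwich}
\cH^{-1}\cG\cH^{-1}\preceq C_1\cH^{-1}\preceq C_1C_2\,\cI^{-1}.
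\end{equation}
This bounds $\cL(\P)$.

It remains to estimate the total variation distance. Let $\psi:=\log\E e^{\bar f}$, so that $2\TV(\P,\P^f)=\E|e^{\bar f-\psi}-1|$. If $\sigma\le1/(4K)$, then $0\le\psi\le K^2\sigma^2$, and \eqref{eq:moments} gives $\E|e^{\bar f-\psi}-1-\bar f|\le C\sigma^2$. By H\"older's inequality,
\[
C\sigma\ge\E|\bar f|\ge(\E\bar f^2)^{3/2}(\E\bar f^4)^{-1/2}\ge c\sigma .
\]
So $\TV(\P,\P^f)\asymp\sigma$ whenever $\sigma$ is at most a small constant $c_0$. The distance $\TV(\P,\P^{tf})$ is non-decreasing in $t\ge0$. Indeed, it is attained on an event $\{f>s\}$, and the $\P^{tf}$-probability of each such event is non-decreasing in $t$. For $\sigma>c_0$, comparison with $t=c_0/\sigma$ gives $\TV(\P,\P^f)\ge c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:info}}

(a) The first assertions follow from Theorem \ref{thm:HW} and Lemma \ref{lem:equiv}. If the width is at most $\gamma$, then $\cE(f)\ge\sech^2(\gamma)\E\|\nabla f\|_2^2$. Lemma \ref{lem:score} and \eqref{eq:moments} give $\cG\preceq C(\gamma)\cH$ and $\cI\preceq C(\gamma)K^2\cH$, and \eqref{eq:sandwich} applies.

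(b) One-parameter families show that $\cL(\P)\ge\Var(f)\E S_f^2/\cE(f)^2\ge1$ for every $f\ne0$. So we may assume $\chi:=\chi(\P)\ge4$. Choose a unit vector $v$ with $\Var(v'X)=\chi$, and let $f_\pm:=v'x\pm x_1$. Both functions have $\cE(f_\pm)\le4$ and $\Var(f_\pm)\ge(\sqrt\chi-1)^2\ge\chi/4$. By the parallelogram law, one of them has $\E S_{f_\pm}^2\ge\E\xi_1^2=\E\omega_1\ge c$. Hence $\cL(\P)\ge c\chi$.

(c) If a measure is $K$-non-critical, its tilts by fields with $\|u\|_\infty\le\frac12K^{-1/2}$ are $4K$-non-critical. Part (a) then bounds the loss. Conversely, if the loss is bounded for $\|u\|_\infty\le\delta$, part (b) bounds the susceptibility there by a constant $C$. Take $K:=\max(1,C,\delta^{-2})$. \qed

\subsection{Proof of Theorem \ref{thm:dense}}

We choose $\Q$ by a variational problem whose optimality condition compares $\Q$ with a Gaussian law. The idea of regularizing an arbitrary measure by a small exponential tilt appears in Klartag's work on convex bodies \cite{Klartag}.

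Put $a:=\varepsilon/3$. For a probability measure $\nu$ on $\Omega$ with mean $m_\nu$ and covariance $\Sigma_\nu$, set
\[
\Gamma_\nu:=\Sigma_\nu+a^{-1}I,\qquad G_\nu:=N(m_\nu,\Gamma_\nu),\qquad\Xi(\nu):=\frac a2\|m_\nu\|_2^2-\frac12\log\det\Gamma_\nu .
\]
Let $\Q$ minimize the continuous function $D(\nu\|\P)-\Xi(\nu)$ over the simplex. Write $m,\Sigma,\Gamma$ for the quantities attached to $\Q$, and define
\[
g(x):=a\,m'x-\frac12(x-m)'\Gamma^{-1}(x-m),\qquad x\in\Omega .
\]
Since $x_i^2=1$, this is a quadratic plus an irrelevant constant. With $\Delta:=m_\nu-m$, direct expansion gives
\begin{align}
\Xi(\nu)-\Xi(\Q)-(\E_\nu g-\E_\Q g)
&=\frac a2\|\Delta\|_2^2+\frac12\Big[\tr(\Gamma^{-1}\Gamma_\nu-I)-\log\det(\Gamma^{-1}\Gamma_\nu)+\Delta'\Gamma^{-1}\Delta\Big]\notag\\
&=\frac a2\|\Delta\|_2^2+D(G_\nu\|G_\Q).\label{eq:bregman}
\end{align}
The right side is of second order in $\nu-\Q$, so $g$ is the gradient of $\Xi$ at $\Q$. The minimizer has full support, because $p\log p$ has slope $-\infty$ at $0$. The first order condition therefore gives $\Q=\P^g$. It follows that
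\[
D(\nu\|\P)-D(\Q\|\P)=D(\nu\|\Q)+\E_\nu g-\E_\Q g.
\]
By minimality the left side is at least $\Xi(\nu)-\Xi(\Q)$. So \eqref{eq:bregman} yields
\begin{equation}\label{eq:transport}
D(\nu\|\Q)\ge\frac a2\|m_\nu-m\|_2^2+D(G_\nu\|G_\Q)\qquad\text{for every }\nu .
\end{equation}

We combine \eqref{eq:transport} with the Gibbs principle $\log\E_\Q e^f=\sup_\nu\{\E_\nu f-D(\nu\|\Q)\}$. The first term of \eqref{eq:transport} gives $\log\E_\Q e^{v'(X-m)}\le\|v\|_2^2/(2a)$. Hence $\Sigma\preceq a^{-1}I$ and $a^{-1}I\preceq\Gamma\preceq2a^{-1}I$.

For a quadratic $f$ we have $\E_\nu f=\E_{G_\nu}f$, since $\tr V=0$. The second term of \eqref{eq:transport} and the Gibbs principle for $G_\Q$ then give $\E_\Q e^f\le\E_{G_\Q}e^f$. Suppose $\|V\|_2\le a/4$, and put $M:=\Gamma^{1/2}V\Gamma^{1/2}$ and $\zeta:=\Gamma^{1/2}(Vm+v)$. Then $\|M\|_2\le1/2$, and evaluating the Gaussian integral gives
\[
\log\E_\Q e^{f-\E_\Q f}\le-\frac12\big[\log\det(I-M)+\tr M\big]+\frac12\zeta'(I-M)^{-1}\zeta\le\frac12\|M\|_F^2+\|\zeta\|_2^2 .
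\]
Thus $\Q$ satisfies $\HW(4/a)$, and $4/a=12/\varepsilon$.

The matrix $W:=\nabla^2g$ is the off-diagonal part of $aI-\Gamma^{-1}=a^2\Sigma(I+a\Sigma)^{-1}$. The latter matrix has spectrum in $[0,a/2]$, so $\|W\|_2\le a/2$. Also
\[
\sum_jW_{ij}^2\le a^4(\Sigma^2)_{ii}\le a^3\Sigma_{ii}\le a^3 .
\]
Now $\partial_ig=(a+(\Gamma^{-1})_{ii})m_i+\sum_jW_{ij}(x_j-m_j)$. Under $\Q$ its mean is at most $2a$ in absolute value, and its variance is at most $a^{-1}a^3$. So $\E_\Q(\partial_ig)^2\le5a^2\le\varepsilon^2$, which proves (a). In particular $\Q$ is $(\gamma+1)$-bounded, and Lemma \ref{lem:equiv} completes the proof of (b). \qed

\section{Proofs of Theorem \ref{thm:lan}, Theorem \ref{thm:class} and Theorem \ref{thm:joint}}\label{sec:stat}

\subsection{Proof of Theorem \ref{thm:lan}}

We need to pass from complex fields to complex couplings. For lattice ferromagnets, results of this kind go back to \cite{LP,Ruelle}. The following version, proved in the appendix, involves no bound on degrees.

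\begin{lem}\label{lem:complex}
If $\mu$ is $\rho$-zero-free, then $\E_\mu e^f\ne0$ for every quadratic $f$ with complex coefficients and $\wid(f)\le\tanh^2(\rho)/64$.
\end{lem}

Zero-free regions are a classical source of central limit theorems; see \cite{MS}. Here Theorem \ref{thm:HW} lets us bound the cumulants by the variance, which may be far smaller than $n$.

(a) By Proposition \ref{ppn:zero}, Theorems \ref{thm:HW} and \ref{thm:info} apply to $\P_n$ with fixed constants. Put $f_t:=t'\cI_n^{-1/2}T$. Then
\begin{equation}\label{eq:ft}
\Var(f_t)=\|t\|_2^2\asymp\sigma(f_t)^2,\qquad\wid(f_t)\le\gamma\sqrt{k/\lambda_n}\,\|t\|_2 .
\end{equation}
Fix a unit vector $t$, and let $R:=c\sqrt{\lambda_n}$ with $c$ small. By Lemma \ref{lem:complex},
\[
\Lambda(z):=\log\E e^{z(f_t-\E f_t)}=\frac{z^2}2+\sum_{j\ge3}a_jz^j
\]
is holomorphic near the disc $|z|\le R$. Since $\|V\|_2\le\wid(f)$ for every quadratic, Theorem \ref{thm:HW} gives $\operatorname{Re}\Lambda(z)\le\Lambda(\operatorname{Re}z)\le CR^2$ on this disc. The Borel--Carath\'eodory inequality then gives $|a_j|\le2CR^{2-j}$. Hence
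\[
|\Lambda(z)-z^2/2|\le4C|z|^3/R\qquad\text{for }|z|\le R/2,
\]
uniformly in the unit vector $t$. Imaginary $z$ gives the convergence of $\Delta_n$. Real $z$ gives the expansion, since the log likelihood ratio at $zt$ is $zt'\Delta_n-\Lambda(z)$.

(b) Let $\ell_n(t)$ be the log likelihood ratio in (a), and fix $\eta>0$. As $\Delta_n=O_p(1)$, part (a) gives $\ell_n(t)\le\ell_n(\Delta_n)-\eta^2/4$ on the sphere $\|t-\Delta_n\|_2=\eta$, with probability tending to one. By concavity the same bound then holds outside the sphere. So the maximum is attained inside it, and every $o_p(1)$-approximate maximizer lies inside it with probability tending to one.

(c) The log pseudo-likelihood is concave in the coordinate $t$. Its gradient at $0$ is $O_p(1)$, by \eqref{eq:equiv}. At a point $s$ with $\wid(f_s)\le1$, its negative second derivative in the direction $t$ is
\[
\sum_i\sech^2(\phi_i+\partial_if_s)(\partial_if_t)^2\ge\sech^2(\gamma+1)\,\|\nabla f_t(X)\|_2^2 .
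\]
By Lemma \ref{lem:score}, $\E\|\nabla f_t\|_2^2\ge c\|t\|_2^2$. For fixed $t$, let $V,v$ be the coefficients of $f_t$. Then $\|Vx+v\|_2^2$ is a constant plus a quadratic $q$. Allowing for the removal of the diagonal of $V^2$, we have
\[
\sigma(q)\le4\|V^2\|_F+2\|V(Vm+v)\|_2\le6\|V\|_2\,\sigma(f_t)\to0
\]
by \eqref{eq:ft}. So $\|\nabla f_t(X)\|_2^2$ differs from its mean by $o_p(1)$. By polarization this holds uniformly over unit vectors $t$. With probability tending to one, the log pseudo-likelihood is therefore strongly concave, with a fixed modulus, on a ball of radius $c\sqrt{\lambda_n}$. It thus has a unique maximizer, which is $O_p(1)$. \qed

\subsection{Proof of Theorem \ref{thm:class}}

(a) Write $\Q=\P^f$, so that $\|V\|_2\le2\gamma$. For $t\in[0,1]$ the model $\P^{tf}$ lies in $\cF(\gamma,b)$, and \eqref{eq:equiv} applies to it. Denote its mean and covariance by $m_t$ and $\Sigma_t$. Put $\sigma_t:=\sigma_{\P^{tf}}(f)$ and $\psi(t):=\log\E_\P e^{tf}$. Then $\psi''(t)=\Var_t(f)\asymp\sigma_t^2$, and
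\[
\Big\|\frac{dm_t}{dt}\Big\|_2=\|\Cov_t(X,f)\|_2\le C\sigma_t,\qquad\Big|\frac{d\sigma_t^2}{dt}\Big|\le2\sigma_t\|V\|_2\Big\|\frac{dm_t}{dt}\Big\|_2\le C\sigma_t^2 .
\]
So $\sigma_t\asymp\sigma_0$ on $[0,1]$, and $d(\P,\Q)\le C\sigma_0$. The two divergences in the statement equal $\int_0^1(1-t)\psi''(t)\,dt$ and $\frac12\int_0^1\min(t,1-t)\psi''(t)\,dt$. Both therefore have order $\sigma_0^2$.

It remains to show that $\sigma_0\le Cd(\P,\Q)$. We have
\[
c\sigma_0^2\le\psi'(1)-\psi'(0)=\frac12\tr\big(V(\Sigma_1-\Sigma_0)\big)+\Big(V\frac{m_0+m_1}2+v\Big)'(m_1-m_0).
\]
The second term is at most $C\sigma_0\|m_1-m_0\|_2$. The first equals
\[
\int_0^1\Cov_t\Big(\frac12(X-m_t)'V(X-m_t),\,f\Big)dt,
\]
which is at most $C\|V\|_F\,\sigma_0$ by \eqref{eq:equiv} and Cauchy--Schwarz. This proves (a).

(b) Given (a), we follow the local entropy method of Le Cam and Birg\'e \cite{Birge}. Write $N_*:=N_\cC(\varepsilon)$. Let $\cC_0$ be a maximal subset of $\cC$ with pairwise distances at least $\varepsilon$, and let $\hat\P$ maximize the likelihood over $\cC_0$. Choose $\P_0\in\cC_0$ with $d(\P,\P_0)<\varepsilon$.

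A subset of $\cC$ which lies in a ball of radius $2r$ is covered by $M(r)$ balls of radius $r$. Iterating, the number of points of $\cC_0$ within $2^{j+1}\varepsilon$ of $\P_0$ is at most
\[
\prod_{i=0}^jM(2^i\varepsilon)\le\exp\Big(\frac43\,4^j\varepsilon^2N_*\Big).
\]
Consider a point at distance at least $2^j\varepsilon$ from $\P_0$. Under $\P_0^{\otimes N}$, its likelihood is at least that of $\P_0$ with probability at most $\exp(-c4^jN\varepsilon^2)$. This follows from (a) and Markov's inequality for the square root of the likelihood ratio. If $N\ge C(N_*+\varepsilon^{-2})$, summing over $j\ge\ell$ shows that the event $E:=\{d(\hat\P,\P_0)\ge2^\ell\varepsilon\}$ has $\P_0^{\otimes N}(E)\le\exp(-c4^\ell N\varepsilon^2/4)$. By the data processing inequality and (a),
\[
\P^{\otimes N}(E)\le\frac{ND(\P\|\P_0)+\log2}{\log(1/\P_0^{\otimes N}(E))}\le C4^{-\ell}.
\]
A large constant $\ell$ gives the upper bound.

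For the lower bound choose $r\ge\varepsilon$ with $\log M(r)\ge r^2N_*/2>0$. Take $M=M(r)\ge2$ members of $\cC$ with pairwise distances in $[r,4r]$. An estimator with error less than $r/2$ identifies the true one. By (a), the divergences between their $N$-fold products are at most $CNr^2$. This is at most $\frac1{10}\log M$ if $N\le cN_*$ with $c$ small. For $M\ge3$, Fano's inequality bounds the average probability of identification by $\frac1{10}+\frac{\log2}{\log3}<\frac34$. For $M=2$, Pinsker's inequality gives the bound $\frac34$ as well. \qed

\subsection{Proof of Theorem \ref{thm:joint}}

By spin flip symmetry assume $B>0$. The model then lies in $\cF(\beta\gamma+B,B)$, so it is zero-free. All constants below are uniform on compact subsets of $(0,\infty)^2$. We drop the subscript $n$ from $A$ and from $\cR=A\one$, and let $\Pi$ be the projection orthogonal to $\one$.

(a) Put $\kappa:=n^{-1}\one'Am\in[-\gamma,\gamma]$ and $\tilde s^2:=\|A\|_F^2+\|\Pi Am\|_2^2$. By \eqref{eq:equiv},
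\[
\Var\Big(\frac{a_1}2X'AX+a_2\one'X\Big)\asymp a_1^2\tilde s^2+n(a_2+\kappa a_1)^2 .
\]
Since $\kappa$ is bounded and $\tilde s^2\le2\gamma^2n$, the eigenvalues have orders $\tilde s^2$ and $n$. We show that $\tilde s\asymp s_n$.

We have $m_i=\E\tanh\phi_i$, $|\phi_i|\le\beta\gamma+B$ and $\Var(\phi_i)\le C\sum_jA_{ij}^2$. Hence, with $\arctanh$ acting coordinatewise,
\begin{equation}\label{eq:mf}
\arctanh m=\beta Am+B\one+e,\qquad\|e\|_2\le C\|A\|_F .
\end{equation}
Griffiths' inequality gives $m_i\ge\tanh B$, so the average $\bar m$ obeys the same bound. As $\tanh$ is $1$-Lipschitz, \eqref{eq:mf} gives $\|\Pi m\|_2\le\|\Pi\arctanh m\|_2\le C\tilde s$. The identity $\bar m\,\Pi\cR=\Pi Am-\Pi A\Pi m$ now yields $s_n\le C\tilde s$.

For the reverse bound, let $q(u):=\arctanh u-\beta\bar\cR u-B$. This function is convex on $[0,1)$ with $q(0)=-B$, and has a unique zero $t=t_n(\beta,B)$ there. Comparing slopes of chords through $t$ gives
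\begin{equation}\label{eq:chord}
(u-t)q(u)\ge B(u-t)^2\quad\text{for }u\in[0,1),\qquad q'(t)\ge B .
\end{equation}
By \eqref{eq:mf},
\[
q(m_i)=\beta\sum_jA_{ij}(m_j-m_i)+\beta(\cR(i)-\bar\cR)m_i+e_i .
\]
Multiply by $m_i-t$ and sum over $i$. The first term contributes $-\frac\beta2\sum_{i,j}A_{ij}(m_i-m_j)^2\le0$. So \eqref{eq:chord} and Cauchy--Schwarz give $B\|m-t\one\|_2\le\beta\|\Pi\cR\|_2+\|e\|_2\le Cs_n$. Therefore
\begin{equation}\label{eq:flat}
\|Am-t\bar\cR\one\|_2\le\gamma\|m-t\one\|_2+\|\Pi\cR\|_2\le Cs_n ,
\end{equation}
and in particular $\tilde s\le Cs_n$.

(b) Suppose such an estimator exists on an open set $U\subset(0,\infty)^2$, which we may take to be bounded. Fix a closed disc $U_0\subset U$. For a small constant $c$, put $\varepsilon_n:=c/(1+s_n)$ and
\[
\Phi_n(\beta,B):=(\beta,B)+\varepsilon_n\big(1,-\bar\cR\,t_n(\beta,B)\big).
\]
By \eqref{eq:chord} and implicit differentiation, $\nabla t_n$ is bounded on $U_0$ uniformly in $n$. So for small $c$ the map $\Phi_n$ sends $U_0$ injectively into $U$, with Jacobian at least $1/4$.

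By \eqref{eq:flat}, the quadratic $\frac12x'Ax-t\bar\cR\one'x$ has $\sigma\le Cs_n$. By \eqref{eq:equiv}, the models at $\theta\in U_0$ and at $\Phi_n(\theta)$ are then within total variation distance $1/2$, if $c$ is small. Their values of $\beta$ differ by $\varepsilon_n$. Hence the error probabilities $p_n(\theta):=\P_\theta(|\hat\beta_n-\beta|\ge\varepsilon_n/2)$ satisfy $p_n(\theta)+p_n(\Phi_n(\theta))\ge1/2$. Integrating over $U_0$ gives $\int_Up_n\ge\mathrm{area}(U_0)/10$ for every $n$. By dominated convergence, no subsequence of $p_n$ can tend to zero pointwise on $U$. This is a contradiction.

(c) By (a), Theorem \ref{thm:lan} applies with $T=(\frac12x'Ax,\one'x)$ and $\lambda_n\asymp s_n^2$. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{ppn:zero}}

Let $Z(z):=\E_\mu e^{z'X}$ and $m_i(z):=Z(z)^{-1}\partial Z(z)/\partial z_i$. Let $\|z\|_\infty\le\rho/2$ and $|\zeta|<\rho/2$. Adding $\zeta$ to the coordinate $z_i$ multiplies $Z(z)$ by $\cosh\zeta+m_i(z)\sinh\zeta$, so this factor is non-zero. Since $|\arctanh y|\le\arctanh|y|$, the values of $\tanh\zeta$ cover the open disc of radius $\tanh(\rho/2)$. It follows that $|m_i(z)|\le\coth(\rho/2)\le3/\rho$.

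Now let $u$ be real with $\|u\|_\infty\le\rho/4$, and let $s\in\Omega$. Apply Cauchy's estimate to $\zeta\mapsto m_i(u+\zeta s)$ on the disc $|\zeta|\le\rho/4$. Under $\mu^{u'x}$ it gives $|\sum_js_j\Cov(X_i,X_j)|\le12/\rho^2$. So all absolute row sums of the covariance matrix are at most $12/\rho^2$, and so is its norm. \qed

\subsection{Proof of Lemma \ref{lem:poincare}}

We use a Bochner type argument, as in \cite{BCDP}. Put
\[
c_i(y):=\frac{\pi(y^i)}{\pi(y)+\pi(y^i)},\qquad D_iF(y):=F(y^i)-F(y),\qquad u_i:=c_iD_iF .
\]
The Glauber generator $LF:=\sum_iu_i$ is self-adjoint in $L^2(\pi)$, and its kernel consists of the constants. Since $-u_i$ is $F$ minus its conditional mean given the other coordinates,
\[
-\E[F\,LF]=\E\|u\|_2^2\le\E\|\nabla F\|_2^2 .
\]
For $i\ne j$ set $b_{ij}:=(1-c_i)(1-c_j)(e^{-4y_iy_j\partial_{ij}H}-1)$. The exponential equals $\pi(y^i)\pi(y^j)/(\pi(y)\pi(y^{ij}))$, and substitution gives
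\[
\frac{1+b_{ij}(y)}{\pi(y)c_i(y)c_j(y)}=\frac1{\pi(y)}+\frac1{\pi(y^i)}+\frac1{\pi(y^j)}+\frac1{\pi(y^{ij})}.
\]
So $\pi c_ic_j/(1+b_{ij})$ is a positive constant on each face $\{y,y^i,y^j,y^{ij}\}$. The sum of $D_iF\,D_jF$ over this face is $16(\partial_{ij}F)^2$. Hence $\E[u_iu_j/(1+b_{ij})]\ge0$, and therefore
\[
\E(LF)^2\ge\E\|u\|_2^2+\E[u'Mu],\qquad M_{ij}:=\frac{b_{ij}}{1+b_{ij}},\quad M_{ii}:=0 .
\]
Now $M_{ij}=-4(1-c_i)y_i\,(\partial_{ij}H)\,y_j(1-c_j)+O((\partial_{ij}H)^2)$. By \eqref{eq:schur}, $\|M\|_2\le4\varepsilon_0+C\varepsilon_0^2\le1/2$ for small $\varepsilon_0$. Thus $\E(LF)^2\ge-\frac12\E[F\,LF]$ for all $F$. Every non-zero eigenvalue of $-L$ is then at least $1/2$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:complex}}

Put $r:=\tanh\rho$. The polynomial $p(y):=\E_\mu\prod_i(1+y_iX_i)=\sum_Sp_Sy^S$ has no zero with $\|y\|_\infty<r$. Let $q(y)=\sum_Sq_Sy^S$ be the multi-affine polynomial which equals $e^f$ on $\Omega$. Then $\E_\mu e^f=\sum_Sp_Sq_S$.

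We use Asano's contraction \cite{Ruelle}. If $a+bz+cw+dzw$ has no zero with $|z|,|w|<1$, then $a+dz$ has no zero with $|z|<1$. To see this, set $w=z$ and consider the product of the roots, which shows $|d|\le|a|$. Put $R:=2/r$, and suppose $q$ has no zero with $\|y\|_\infty<R$. Contracting each pair $(z_i,w_i)$ in $p(rz)q(Rw)$ shows that $\sum_Sp_Sq_S(2z)^S\ne0$ for $\|z\|_\infty<1$. The choice $z=\frac12\one$ then proves the lemma.

So fix $y$ with $\|y\|_\infty<R$; we show that $q(y)\ne0$ by a standard polymer induction. On $\Omega$, the function $e^f$ is a non-zero multiple of $\prod_e(1+t_ex^e)$. Here $e$ runs over sets of size one or two, and $t_e$ is the hyperbolic tangent of the corresponding coefficient of $f$. With $u_e:=2R^2|t_e|$, we have
\[
\max_i\sum_{e\ni i}u_e\le4R^2\,\wid(f)\le1/4.
\]

Call a non-empty family $\mathcal S$ of such sets a \emph{cluster at $i$} if it is connected under intersection and its union contains $i$. We claim that
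\begin{equation}\label{eq:cluster}
\sum_{\mathcal S\text{ cluster at }i}\ \prod_{e\in\mathcal S}u_e\le\frac12 .
\end{equation}
Let $W_\ell$ be one plus the maximum over $i$ of this sum, restricted to $|\mathcal S|\le\ell$. Delete from a cluster at $i$ the sets containing $i$. Each remaining component is a cluster at some $j$ for which $\{i,j\}$ was deleted, and different components have different $j$. Hence
\[
W_{\ell+1}\le\max_i\prod_{e\ni i}(1+u_eW_\ell)\le e^{W_\ell/4}.
\]
Since $W_0=1$ and $e^{3/8}<3/2$, all $W_\ell$ are at most $3/2$. This proves \eqref{eq:cluster}.

For $U\subset[n]$, reduce $\prod_{e\subset U}(1+t_ex^e)$ using $x_i^2=1$, and let $Z_U$ be the value of the result at $y$. Grouping terms by the cluster which contains a given $i\in U$,
\[
Z_U=Z_{U\setminus\{i\}}+\sum_{\mathcal S}\alpha(\mathcal S)\,Z_{U\setminus\cup\mathcal S},\qquad|\alpha(\mathcal S)|\le\prod_{e\in\mathcal S}R^2|t_e| .
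\]
The sum is over clusters at $i$ inside $U$. We show by induction on $|U|$, starting from $Z_\emptyset=1$, that $|Z_U/Z_{U\setminus\{i\}}-1|\le1/2$. A cluster covers at most $|\mathcal S|+1$ points, so the induction hypothesis gives $|Z_{U\setminus\cup\mathcal S}/Z_{U\setminus\{i\}}|\le2^{|\mathcal S|}$. The inductive step then follows from \eqref{eq:cluster}. Thus $Z_{[n]}\ne0$, and so $q(y)\ne0$. \qed

\end{document}
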